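\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}

\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\F{\mathbb{F}}
\newcommand\PP{\mathbb{P}}
\newcommand\G{\mathbf{G}}
\newcommand\SL{\operatorname{SL}}
\newcommand\GL{\operatorname{GL}}
\newcommand\End{\operatorname{End}}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\dist{\operatorname{dist}}
\newcommand\mf{\mathfrak}
\newcommand\eps{\varepsilon}

\begin{document}

\title{On generic elements in word balls of linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the typical element of a large ball in the Cayley graph of a linear group, for an arbitrary finite generating set. We show that a proper subvariety contains an exponentially small proportion of the ball. This holds for all cocompact irreducible lattices of higher rank, for all irreducible lattices of rank two, such as $\SL_3(\Z)$, and for their finitely generated Zariski-dense subgroups. We deduce a large sieve and a Hilbert irreducibility theorem for word balls. For the other arithmetic groups the problem is reduced to parabolic subgroups.
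\end{abstract}

\maketitle

\section{Introduction}

Fix a group $\Gamma$ and a finite symmetric generating set $\Sigma$. Write $|g|$ for the word length and $B(n)=\{g:|g|\le n\}$, and put
$$\alpha=\alpha_\Sigma:=\lim_{n\to\infty}\frac{\log|B(n)|}{n}.$$
A subset $Z\subset\Gamma$ is \emph{exponentially small} if there is $c>0$ such that $|B(n)\cap Z|\le e^{-cn}|B(n)|$ for all large $n$.

Breuillard, Cornulier, Lubotzky and Meiri \cite{BCLM} proved that linear groups which are not virtually solvable have exponential conjugacy growth. Their key statement \cite[Theorem 7.1]{BCLM} concerns a Zariski-dense subgroup of a simple algebraic group: it takes exponentially many proper subvarieties of bounded degree to cover $B(n)$. This leaves open what most elements of the ball look like. A single subvariety might contain half of them.

For other ways of counting, the typical element is well understood. A random walk escapes proper subvarieties exponentially fast \cite{Ao,BB}. By means of expansion \cite{BG,SGV} and the large sieve, one knows that it ends at an element which has the generic Galois group and is not a proper power \cite{Ri,Ko,JKZ,LM}. For norm balls in lattices, see \cite{GN}. For word balls, the genericity theorems we are aware of use negative curvature. They are due, among others, to Gekhtman--Taylor--Tiozzo for hyperbolic groups \cite{GTT}, Yang for groups with a contracting element \cite{Ya}, Choi for mapping class groups \cite{Ch}, and Ding--Yang for acylindrically hyperbolic groups \cite{DY}. Irreducible lattices of higher rank are not acylindrically hyperbolic. To our knowledge, the following statement was not known for any one of them.

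\begin{theorem}\label{lattices}
Let $G$ be a connected semisimple Lie group of real rank at least two, with trivial centre and no compact factor, and let $\Lambda$ be an irreducible lattice in $G$. Suppose that $\Lambda$ is cocompact or that $G$ has real rank two. Let $\Gamma$ be a finitely generated Zariski-dense subgroup of $\Lambda$, for instance $\Lambda$ itself. Then for every finite generating set of $\Gamma$, every proper algebraic subset of $G$ meets $\Gamma$ in an exponentially small set.
\end{theorem}

This follows from a more general statement. Let $\G\subset\SL_d$ be a connected algebraic $\Q$-group which is \emph{$\Q$-simple}, meaning that its Lie algebra is simple over $\Q$. Simple groups over number fields are included by restriction of scalars. Let $\Gamma\subset\G(\Q)$ be finitely generated and Zariski dense. Denote by $S$ the finite set of places of $\Q$ at which $\Gamma$ is unbounded, and set
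$$r:=\sum_{v\in S}\operatorname{rank}_{\Q_v}\G .$$

\begin{theorem}\label{main}
Let $\Sigma$ be any finite symmetric generating set of $\Gamma$. Assume one of the following:
\begin{enumerate}
\item[(a)] $\G$ is anisotropic over $\Q$;
\item[(b)] $r\le 2$;
\item[(c)] there is $c'>0$ such that, for all large $n$, every coset of every proper parabolic $\Q$-subgroup contains at most $e^{-c'n}|B(n)|$ elements of $B(n)$.
\end{enumerate}
Then there is $c=c(\Gamma,\Sigma)>0$ such that every proper subvariety $V$ of $\G$ satisfies
$$|B(n)\cap V|\le e^{-cn}|B(n)|\qquad\text{for all } n\ge n_0(\Gamma,\Sigma,\deg V).$$
\end{theorem}

Case (a) covers the cocompact $S$-arithmetic groups. Case (b) covers $\SL_3(\Z)$, $\mathrm{Sp}_4(\Z)$, $\SL_2(\Z[\sqrt2])$ and $\SL_2(\Z[1/p])$. Condition (c) is vacuous under (a), and it is obviously necessary. Thus parabolic subgroups are the only possible obstruction in general. We have not been able to verify (c) for $\SL_d(\Z)$ with $d\ge4$, and that case remains open.

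Theorem \ref{main} allows the group sieve of \cite{LM} to be run in word balls. Let $\pi_p$ denote reduction modulo $p$.

\begin{theorem}\label{sieve}
In the situation of Theorem \ref{main}, suppose that $\G$ is simply connected. Let $\mathcal P$ be a set of primes of positive lower density at which $\G$ splits, and let $\kappa>0$. If $Z\subset\Gamma$ satisfies $|\pi_p(Z)|\le(1-\kappa)|\G(\F_p)|$ for all large $p\in\mathcal P$, then $Z$ is exponentially small.
\end{theorem}

\begin{corollary}\label{hilbert}
Under the same assumptions on $\G$, $\Gamma$ and $\Sigma$, the following sets are exponentially small:
\begin{enumerate}
\item every subset of $\Gamma$ which is thin in $\G(\Q)$ in the sense of Serre;
\item the set of elements whose characteristic polynomial has a smaller Galois group than that of the generic point of $\G$;
\item the set $\{x^k:x\in\Gamma,\ k\ge2\}$ of proper powers.
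\end{enumerate}
\end{corollary}

For example, in every Cayley graph of $\SL_3(\Z)$, all but an exponentially small proportion of the ball consists of matrices whose characteristic polynomial is irreducible with Galois group $S_3$.

\medskip
\noindent\emph{About the proof.} We use no information about word geodesics. Instead we form products $xsy$, where $s$ is taken from a fixed finite set and puts two flags in general position, as in the work of Abels--Margulis--Soifer \cite{AMS} and Quint \cite{Qu}. The factors can then be recovered from the product and from a point of $\R^r$. This gives $|B(n)|\ll n^re^{\alpha n}$. The main new observation is that the point of $\R^r$ can itself be recovered when $y$ lies in a proper reductive subgroup. It follows that the Poincar\'e series of such a subgroup converges at $\alpha$. The passage from products to Poincar\'e series is in the spirit of the gap criterion of Dal'bo--Otal--Peign\'e \cite{DOP}.

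We then cut the elements of a subvariety of polynomial density into short blocks, and find so many subwords in cosets of subgroups that this convergence is violated. Hence densities decay faster than any polynomial. A drift inequality for heights, modelled on Eskin--Margulis \cite{EM}, improves this to exponential decay. For the sieve we reduce modulo exponentially large primes, as in \cite{BCLM}, and apply the method of Bourgain--Gamburd \cite{BG}.

\medskip
\noindent\emph{Outline of the paper.} Section \ref{sketch} illustrates the main observation on an orthogonal group, and Section \ref{prelim} fixes notation. Sections \ref{products} and \ref{poincare} treat products and Poincar\'e series. Rapid decay is proved in Section \ref{rapid}, and Theorems \ref{lattices} and \ref{main} in Section \ref{expo}. Section \ref{sievesec} contains the sieve. Section \ref{concluding} discusses the hypotheses and an open problem.

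\section{Sketch of proof: a particular case}\label{sketch}

Let $\Gamma=\SL_d(\Z)$ and let $Y=\mathrm{SO}(q,\Z)$, where $q$ is a non-degenerate integral symmetric bilinear form. We sketch why, for every $\Sigma$,
\begin{equation}\label{soq}
\sum_{y\in Y}e^{-\alpha|y|}<\infty .
\end{equation}
Since $|B(n)|\ge e^{\alpha n}$, this already shows that $Y$ has density zero in the balls.

Fix two complete flags $\xi^+,\xi^-$ in $\R^d$. Given $x\in\Gamma$ and $y\in Y$, choose $s$ of bounded length such that the flags $y\xi^+$ and $(xs)^{-1}\xi^-$ are uniformly transverse. They determine a basis $f_1,\dots,f_d$ of unit vectors, with $f_i$ in the $i$-th subspace of $y\xi^+$. Two subspaces whose dimensions add up to more than $d$ cannot be $q$-orthogonal. So we may also require of $s$ that $|q(f_i,f_j)|\gg1$ whenever $i+j>d$.

Suppose that $xsy=x's'y'$ for two such triples. Then $\gamma=yy'^{-1}$ carries the second pair of flags to the first, so that $\gamma f'_i=a_if_i$ for some scalars $a_i$. As $\gamma$ preserves $q$, we get $|a_ia_d|\asymp1$ for all $i$, including $i=d$. Thus $\gamma$ is bounded, and the map $(x,y)\mapsto xsy$ has fibres of bounded size. For $\sigma$ slightly larger than $\alpha$ this gives
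$$\sum_{x\in\Gamma}e^{-\sigma|x|}\sum_{y\in Y}e^{-\sigma|y|}\ll\sum_{g\in\Gamma}e^{-\sigma|g|}.$$
Cancelling the common factor and letting $\sigma\to\alpha$ yields \eqref{soq}.

\section{Preliminaries and notation}\label{prelim}

\subsection{Conventions}
From now on $\G$, $\Gamma$, $S$ and $r$ are as in the introduction. Hypotheses (a)--(c) are not used before Proposition \ref{rapidprop}. Implied constants, and constants called $C$ or $c$, may depend on $\G,\Gamma,\Sigma$. We have $\alpha>0$ by the Tits alternative, and $|B(n)|\ge e^{\alpha n}$ by submultiplicativity.

Let $\mf g$ be the Lie algebra of $\G$ over $\Q$ and let $E=\bigwedge\mf g$ be its exterior algebra. We fix bases of all representations that occur and use the corresponding sup norms $\|\cdot\|_v$. Recall that finite subgroups of $\GL_d(\Q)$ have bounded order.

\subsection{Subvarieties}
A subvariety is a Zariski-closed subset of $\G(\mathbb C)$. Its degree is the sum of the degrees of its irreducible components in the space of $d\times d$ matrices. The degree is invariant under left and right translations, and $\deg(V\cap V')\le\deg V\deg V'$. An irreducible variety of degree at most $D$ is the zero set of polynomials of degree at most $D$ (see \cite{He} for these facts). Put
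$$\delta_{t,D}(n):=e^{-\alpha n}\max\{|B(n)\cap V|:\ \dim V\le t,\ \deg V\le D\}.$$
A function of $n$ \emph{decays rapidly} if it is $O_A(n^{-A})$ for every $A$.

\subsection{Heights}\label{heights}
Let $h$ be the absolute logarithmic Weil height on projective space. The height of a subspace is that of its Pl\"ucker point. By Cramer's rule, a subspace of height at most $R$ has a basis and a system of equations with coefficients of height $O(R+1)$. Hence subspaces obtained from it by boundedly many operations of linear algebra (intersection, orthogonal complement, stabilizer in $\mf g$) have height $O(R+1)$.

Let $W$ be a non-trivial absolutely irreducible representation of $\G$ over a number field $K$. For $x\in\Gamma$, let $h_W(x)$ be the height of its image in $\PP(\End W)$. The kernel of $\Gamma\to\mathrm{PGL}(W)$ is finite, because its Zariski closure is a proper normal $\Q$-subgroup of $\G$. A projective space has $O(e^{CR})$ points over $K$ of height at most $R$. So there is $c_0=c_0(W)>0$ such that
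\begin{equation}\label{lowheight}
|\{x\in\Gamma:h_W(x)\le c_0m\}|\ll e^{\alpha m/2}\qquad(m\ge1).
\end{equation}

\subsection{Local structure}
For $v\in S$, choose a maximal $\Q_v$-split torus of $\G$. Let $L_v$ be its centralizer in $\G(\Q_v)$, let $P_v^\pm=L_vU_v^\pm$ be opposite minimal parabolic subgroups, and let $\Delta_v$ be the set of simple roots. Roots and weights are always taken relative to this torus, and $w_\mu$ denotes the component of weight $\mu$ of a vector $w$. For $\beta\in\Delta_v$, let $U_\beta\subset U_v^+$ be the unipotent radical of the maximal parabolic subgroup attached to $\beta$. Its Lie algebra is spanned by those iterated brackets of simple root vectors which involve at least one vector of weight $\beta$.

The torus is cocompact in $L_v$. There is thus a proper homomorphism $\log$ from $L_v$ to a real vector space of dimension $|\Delta_v|$, on which the weights are linear forms, such that
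\begin{equation}\label{weight}
\|aw_\mu\|_v\asymp e^{\mu(\log a)}\|w_\mu\|_v\qquad(a\in L_v).
\end{equation}
We extend $\log$ to $P_v^+$ by making it trivial on $U_v^+$. Taking products over $v\in S$, we obtain groups $G_S$, $P^\pm$, $U^+$, $L=P^+\cap P^-$ and a homomorphism $\log:P^+\to\R^r$. The set $\Delta=\bigsqcup_v\Delta_v$ is a basis of the dual of $\R^r$. The group $\Gamma$ is discrete in $G_S$, since it is bounded at the other places and integral at almost all of them.

Finally, fix a compact set $\Omega$ with $G_S=\Omega P^+=P^-\Omega$. For every $y\in\Gamma$, fix $\omega_y\in\Omega$ with $y\in\omega_yP^+$.

\section{Transverse products}\label{products}

The first lemma is a standard general position argument.

\begin{lemma}\label{generic}
Let $\mathcal F\subset\Q[\G]$ be a finite-dimensional subspace and let $J\ge1$. There is a finite set $F\subset\Gamma$ with the following property. For any places $v_1,\dots,v_J\in S$ and any $f_j\in\mathcal F\otimes\Q_{v_j}$, some $s\in F$ satisfies $|f_j(s)|_{v_j}\gg\|f_j\|_{v_j}$ for all $j$.
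\end{lemma}

\begin{proof}
Let $m=\dim\mathcal F$. As $\Gamma$ is not contained in a finite union of proper subvarieties, we can choose inductively a set $F$ of $Jm$ elements such that the evaluations at any $m$ of them form a basis of $\mathcal F^*$. The maximum of $|f|_v$ over $m$ such elements is then a norm on $\mathcal F\otimes\Q_v$. So, for a suitable constant, each $f_j$ excludes fewer than $m$ elements of $F$.
\end{proof}

For $y\in\Gamma$, $w\in E$, $v\in S$ and a weight $\mu$ at $v$, consider the polynomial map
$$p_\mu=p_{y,w,v,\mu}:U_v^+\to E\otimes\Q_v,\qquad p_\mu(u)=(u\,\omega_y^{-1}w)_\mu .$$
These maps lie in a fixed finite-dimensional space, on which we fix a norm.

\begin{lemma}\label{transverse}
There are a finite set $F\subset\Gamma$ and a compact set $\mathcal C\subset G_S$ such that, for all $x,y\in\Gamma$ and $w\in E$, one can find $s\in F$ and $\phi\in\mathcal C$ with
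\begin{enumerate}
\item[(i)] $xs\phi^{-1}\in P^-$ and $\phi y\in P^+$;
\item[(ii)] $\|(\phi w)_\mu\|_v\gg\|p_{y,w,v,\mu}\|$ for every $v\in S$ and every weight $\mu$ at $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
At each place the open cell $P_v^-U_v^+$ is the non-vanishing locus of a regular function $\Theta_v$, namely the determinant of the block of $\Ad(g)$ corresponding to $\operatorname{Lie}U_v^+$. Let $u(g)$ be the $U_v^+$-component of an element $g$ of this cell. For a fixed large integer $m$, the maps $g\mapsto\Theta_v(g)^mp_\mu(u(g))$ are regular on $\G$, of bounded degree, and of norm comparable to $\|p_\mu\|$.

Write $x\in P^-\omega$ with $\omega\in\Omega$. Translation by $\omega$ and $\omega_y$ changes the norms of functions of bounded degree by bounded factors. Apply Lemma \ref{generic} to the translates of the $\Theta_v$ and of the coordinates of the above maps. We obtain $s$ in a fixed finite set such that $g=\omega s\omega_y$ has the following two properties. First, $|\Theta_v(g)|_v\gg1$ for all $v$, so that $u=u(g)$ lies in a fixed compact subset of $U^+$. Second, $\|p_\mu(u)\|_v\gg\|p_\mu\|$ for all $v$ and $\mu$. Take $\phi=u\omega_y^{-1}$.
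\end{proof}

We call $\phi$ the \emph{frame} and $\log(\phi y)\in\R^r$ the \emph{position} of the triple $(x,s,y)$. The position has norm $O(|y|+1)$.

\begin{lemma}\label{fibres}
Let $(x,s,y)$ and $(x',s',y')$ be two such triples, with frames $\phi$ and $\phi'$, and suppose that $xsy=x's'y'$. Then
$$a:=\phi\,yy'^{-1}\phi'^{-1}$$
belongs to $L$, and $\log a$ is the difference of the two positions. Among the triples with a given product, at most $O(\rho^r)$ have their position in a given ball of radius $\rho\ge1$.
\end{lemma}

\begin{proof}
We have $a=(\phi y)(\phi'y')^{-1}\in P^+$ and $a=(xs\phi^{-1})^{-1}(x's'\phi'^{-1})\in P^-$, whence the first assertion. If the positions differ by at most $1$, then $yy'^{-1}$ lies in a fixed compact subset of $G_S$, hence in a fixed finite set. The product, together with $s$ and $y$, determines $x$.
\end{proof}

\begin{proposition}\label{poly}
For all $n\ge1$ we have $e^{\alpha n}\le|B(n)|\ll n^re^{\alpha n}$.
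\end{proposition}

\begin{proof}
Let $F\subset B(l)$. By Lemmas \ref{transverse} and \ref{fibres}, $|B(n-l)|^2\le Cn^r|B(2n-l)|$ for $n>l$. The function $f(n)=|B(n-l)|/(2^rCn^r)$ therefore satisfies $f(n)^2\le f(2n)$. Hence $f(n)\le\lim_j f(2^jn)^{1/2^j}=e^{\alpha n}$.
\end{proof}

We shall use this bound constantly and without further reference.

\section{Poincar\'e series of stabilizers}\label{poincare}

Let $z$ be a rational point of $\PP(E)$. We call $z$ \emph{reductive} if the identity component of its stabilizer is a proper reductive subgroup of $\G$. We call $z$ \emph{parabolic} if it is the Pl\"ucker point of the Lie algebra of the unipotent radical of a proper parabolic $\Q$-subgroup. In that case the parabolic subgroup is the stabilizer of $z$.

\begin{lemma}\label{state}
To each rational Lie subalgebra $\mf h\neq0,\mf g$ one can attach a point $z(\mf h)$, either reductive or parabolic, in a $\G(\Q)$-equivariant way and with $h(z(\mf h))\ll h(\mf h)+1$.
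\end{lemma}

\begin{proof}
The normalizer $\mathbf N_0$ of $\mf h$ is a proper subgroup, as $\mf h$ is not an ideal. If its unipotent radical is trivial, take the Pl\"ucker point of $\mf h$. Otherwise let $\mathbf N_{i+1}$ be the normalizer of the unipotent radical of $\mathbf N_i$. These radicals increase, so they stabilize after at most $\dim\G$ steps. By the theorem of Borel and Tits \cite{BT}, the group reached is parabolic, and we take the corresponding point.

If $\mf n$ is the Lie algebra of an algebraic subgroup, then that of its unipotent radical is $\mf n\cap\mf n^\perp$, the orthogonal being taken for the Killing form of $\mf g$. The height bound thus follows from \S\ref{heights}.
\end{proof}

A parabolic point $z$ is a highest weight line. It generates an absolutely irreducible $\Q$-subrepresentation $E_z$ of $E$, and only finitely many $E_z$ occur. For $v\in S$, the $U_v^+$-fixed space in $E_z\otimes\Q_v$ is a line, which is a translate of $z$. Let $\lambda_v$ be its weight. The unipotent radical defining $z$ meets every simple factor of $\G$, since the Galois group permutes these factors transitively. So $\sum_v\lambda_v$ is dominant and is non-zero on every irreducible component of the root system. Consequently
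\begin{equation}\label{positive}
\sum_{v\in S}\lambda_v=\sum_{\beta\in\Delta}m_\beta\,\beta\qquad\text{with all }m_\beta>0.
\end{equation}

Let $z=[w]$ and $R\ge1$. We say that $y\in\Gamma$ \emph{pins} the root $\beta\in\Delta_v$, relative to $(z,R)$, if
$$\dist_v\big(\omega_y^{-1}w,\ (E\otimes\Q_v)^{U_\beta}\big)\ge e^{-R}\|w\|_v .$$
We say that $y$ is \emph{$(z,R)$-rigid} in either of two cases:
\begin{itemize}
\item $y$ pins every root of $\Delta$;
\item $r=2$, the point $z$ is parabolic, and $y$ pins at least one root of $\Delta$.
\end{itemize}

\begin{proposition}\label{series}
Let $z,z'$ be rational points of $\PP(E)$ and let $R\ge1$. Let $Y$ be the set of $(z,R)$-rigid elements $y\in\Gamma$ with $yz'=z$. Then, uniformly in $z,z',R$,
$$\sum_{y\in Y}e^{-\alpha|y|}\ll R^r.$$
\end{proposition}

\begin{proof}
Let $z=[w]$. Suppose that $y$ pins $\beta\in\Delta_v$, and put $w'=\omega_y^{-1}w$. The $U_\beta$-fixed space is the common kernel of the elements of $\operatorname{Lie}U_\beta$. So there is a monomial $X_j\cdots X_1$ of bounded length in a fixed finite set of simple root vectors, with some $X_i$ of weight $\beta$, and there is a weight $\nu$, such that
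$$\|X_j\cdots X_1w'_\nu\|_v\gg e^{-R}\|w\|_v.$$
The same lower bound then holds for $X_{i-1}\cdots X_1w'_\nu$ and for $X_i\cdots X_1w'_\nu$. These two vectors have weights $\mu$ and $\mu+\beta$ for some $\mu$. They are derivatives at the identity of $p_\mu$ and of $p_{\mu+\beta}$. Therefore $\|p_\mu\|$ and $\|p_{\mu+\beta}\|$ are $\gg e^{-R}\|w\|_v$.

For each $(x,y)\in\Gamma\times Y$, choose $s$ and $\phi$ by Lemma \ref{transverse}. For every root $\beta$ pinned by $y$ we get a weight $\mu$ with
\begin{equation}\label{active}
e^{-R}\|w\|_v\ll\|(\phi w)_\mu\|_v,\ \|(\phi w)_{\mu+\beta}\|_v\ll\|w\|_v .
\end{equation}
The set of pinned roots, together with these weights, will be called the type of $(x,y)$. There are boundedly many types.

Take two pairs of the same type with the same product $xsy=x's'y'$, and let $a=(a_v)\in L$ be as in Lemma \ref{fibres}. Since $yy'^{-1}$ fixes $z$, we have $yy'^{-1}w=\chi w$ with $\chi\in\Q^\times$. In other words $a\phi'w=\chi\,\phi w$. Comparing the components in \eqref{active} by means of \eqref{weight}, we see that $\mu(\log a_v)$ and $(\mu+\beta)(\log a_v)$ both equal $\log|\chi|_v+O(R)$. Hence
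\begin{equation}\label{pinned}
\beta(\log a)=O(R)\qquad\text{for every pinned root }\beta.
\end{equation}
If all the roots are pinned, this says that $\log a=O(R)$.

Suppose instead that we are in the second case of the definition of rigidity. The linear map sending $w'\in E_z\otimes\Q_v$ to the function $u\mapsto(uw')_{\lambda_v}$ is injective, because every non-zero $U_v^+$-stable subspace contains the fixed line. By Lemma \ref{transverse}(ii), $\|(\phi w)_{\lambda_v}\|_v\asymp\|w\|_v$, and likewise for $\phi'$. So $\lambda_v(\log a_v)=\log|\chi|_v+O(1)$. For $v\notin S$ we have $|\chi|_v=1$, since $\chi$ is an eigenvalue of an element of a bounded group. The product formula gives $\sum_{v\in S}\lambda_v(\log a_v)=O(1)$. By \eqref{positive}, this linear form and the pinned root are independent. As $r=2$, \eqref{pinned} again yields $\log a=O(R)$.

By Lemma \ref{fibres}, the map $(x,y)\mapsto xsy$ from $\Gamma\times Y$ to $\Gamma$ has fibres of size $O(R^r)$. For $\alpha<\sigma<2\alpha$ it follows that
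$$\sum_{x\in\Gamma}e^{-\sigma|x|}\sum_{y\in Y}e^{-\sigma|y|}\ll R^r\sum_{g\in\Gamma}e^{-\sigma|g|}<\infty .$$
Cancel the sum over $\Gamma$ and let $\sigma$ decrease to $\alpha$.
\end{proof}

For reductive points the rigidity condition is automatic.

\begin{lemma}\label{reductive}
There is a constant $C$ such that, if $z$ is reductive and $R\ge C(h(z)+1)$, then every $y\in\Gamma$ is $(z,R)$-rigid.
\end{lemma}

\begin{proof}
Let $\mathcal X$ be the set of vectors of $E\otimes\overline\Q$ fixed by the unipotent radical of some proper parabolic subgroup. It is a $\G$-invariant cone. It is Zariski closed because flag varieties are complete, and it is Galois invariant. So $\mathcal X$ is defined by a finite list of homogeneous integer polynomials.

Write $z=[w]$ with $w$ a primitive integer vector. We claim that $w\notin\mathcal X$. Let $\mf n$ be the Lie algebra of the stabilizer of $z$. Then $\mf g=\mf n\oplus\mf m$ with $\mf m=\mf n^\perp\ne0$. The subspace $\mf m+[\mf m,\mf m]$ is a rational ideal, so it equals $\mf g$. If $\mf n$ contained the nilradical $\mf u$ of a proper parabolic subalgebra $\mf p$, we would have $\mf m\subset\mf u^\perp=\mf p$ and hence $\mf g=\mf p$. This proves the claim.

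Some polynomial $f$ of the list therefore takes at $w$ a non-zero integer value, of size $e^{O(h(z)+1)}$. So $|f(w)|_v\ge e^{-O(h(z)+1)}\|w\|_v^{\deg f}$ for each $v\in S$. It follows that $w$ is at distance at least $e^{-O(h(z)+1)}\|w\|_v$ from $\mathcal X(\Q_v)$. This set contains $\omega_y(E\otimes\Q_v)^{U_\beta}$ for all $y$ and all $\beta\in\Delta_v$.
\end{proof}

\section{Rapid decay on subvarieties}\label{rapid}

We first relate a subvariety to its stabilizer.

\begin{lemma}\label{cs}
Let $V$ be irreducible, of dimension $t\ge1$ and degree at most $D$, and let $H=\{g\in\G:gV=V\}$. Then
$$\Big(\frac{|B(2m)\cap V|}{e^{2\alpha m}}\Big)^2\ll m^{3r}\Big(\max_{x\in\Gamma}\frac{|B(m)\cap Hx|}{e^{\alpha m}}+\delta_{t-1,D^2}(m)\Big).$$
\end{lemma}

\begin{proof}
Count the pairs $(x,y)\in B(m)^2$ with $xy\in V$. By the Cauchy--Schwarz inequality,
$$|B(2m)\cap V|^2\le|B(m)|\sum_{x,x'\in B(m)}|B(m)\cap x^{-1}V\cap x'^{-1}V|.$$
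Unless $x'\in Hx$, the variety $x^{-1}V\cap x'^{-1}V$ has dimension less than $t$ and degree at most $D^2$.
\end{proof}

\begin{proposition}\label{rapidprop}
Under the hypotheses of Theorem \ref{main}, $\delta_{t,D}$ decays rapidly for all $t<\dim\G$ and all $D$.
\end{proposition}

\begin{proof}
Suppose not, and take a counterexample with $t$ minimal. Clearly $t\ge1$. There are then $A,D>0$ and, for arbitrarily large $n$, an irreducible $V$ of dimension $t$ and degree at most $D$ such that
\begin{equation}\label{big}
|B(n)\cap V|\ge n^{-A}e^{\alpha n}.
\end{equation}
Let $H$ be the stabilizer of $V$ under left translation. We apply Lemma \ref{cs} with $m=\lceil n/2\rceil$. Since $\delta_{t-1,D^2}$ decays rapidly, we get
\begin{equation}\label{bigcoset}
|B(m)\cap Hx|\ge n^{-O(1)}e^{\alpha m}\qquad\text{for some }x\in\Gamma.
\end{equation}
In particular $H\cap\Gamma$ is infinite, and the Lie algebra $\mf h$ of $H$ is non-zero and proper.

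Fix an integer $k>A+2r+2$. Step 4 will provide a constant $\theta\in(0,1)$ depending only on $\Gamma$ and $\Sigma$. Put $\eta=\theta/(8k)$ and $b=(r+1)/\eta$, and choose $\eps>0$ with
\begin{equation}\label{epsilon}
\eps\,\big(k+(k+1)(b+2r)\big)<1.
\end{equation}
We take $n$ large in terms of all these constants. Let $\ell=\lfloor n^\eps\rfloor$ and $N=\lfloor n/\ell\rfloor$. For every $g\in B(n)\cap V$, fix a factorization
$$g=g_1\cdots g_N\,g_*,\qquad g_i\in B(\ell),\quad g_*\in B(n-N\ell),$$
and put $x_i=g_1\cdots g_i$. We shall discard boundedly many sets of elements $g$, each of size $o(n^{-A}e^{\alpha n})$. So at least half of $B(n)\cap V$ will remain.

\medskip\noindent\emph{Step 1: heavy translates.}
Let $A'=A+2r+2$. Call a translate $V'=xVx'$, with $x,x'\in\Gamma$, \emph{heavy} if
$$|B(\ell)\cap V'|\ge n^{-A'}e^{\alpha\ell}.$$
Two distinct translates share at most $\delta e^{\alpha\ell}$ points of $B(\ell)$, where $\delta=\delta_{t-1,D^2}(\ell)$ decays rapidly in $n$. There are fewer than $T=\lceil n^{A'+r+1}\rceil$ heavy translates. Otherwise, $T$ of them would cover at least $(Tn^{-A'}-T^2\delta)e^{\alpha\ell}>|B(\ell)|$ points of $B(\ell)$. Hence at most $T^2\delta e^{\alpha\ell}$ points of $B(\ell)$ lie in two heavy translates.

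For $0\le i<N$, the block $g_{i+1}$ lies in
$$V_i:=x_i^{-1}\,V\,(g_{i+2}\cdots g_Ng_*)^{-1}.$$
There are $O(n^{2r}e^{\alpha(n-\ell)})$ possibilities for the two translating elements. So the number of $g$ for which some $V_i$ is not heavy, or some block lies in two heavy translates, is
$$\ll n^{2r+1}(n^{-A'}+T^2\delta)\,e^{\alpha n}.$$
We discard these $g$.

\medskip\noindent\emph{Step 2: the stabilizers have small height.}
Let $V'$ be heavy, and let $I$ be the space of polynomials of degree at most $D$ which vanish on $B(\ell)\cap V'$. Each of them vanishes on $V'$. Otherwise $B(\ell)\cap V'$ would lie in a variety of dimension less than $t$ and degree at most $D^2$, contradicting $\delta<n^{-A'}$. Thus $V'$ is the zero set of $I$, and the left stabilizer of $V'$ is the stabilizer of $I$. Now $I$ is cut out by boundedly many rational linear equations of height $O(\ell)$. So the Lie algebra $\mf h'$ of this stabilizer is rational, of height $O(\ell)$.

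Put $z(V')=z(\mf h')$, as in Lemma \ref{state}. The algebra $\mf h$ is rational too, being conjugate to $\mf h'$ under $\Gamma$. For each remaining $g$ we have
\begin{equation}\label{zi}
z_i:=z(V_i)=x_i^{-1}z(\mf h),\qquad h(z_i)\ll\ell\qquad(0\le i<N).
\end{equation}
The group $H\cap\Gamma$ fixes $z(\mf h)$. Under (a) or (c), \eqref{bigcoset} prevents $z(\mf h)$ from being parabolic. So either all the $z_i$ are reductive, or $r\le2$ and they are all parabolic.

\medskip\noindent\emph{Step 3: few points $z_i$ occur often.}
If $y\in B(\ell)$ lies in exactly one heavy translate $V'$, put $\zeta(y)=z(V')$. The point $z_i$ is now determined in two ways. By \eqref{zi} it is a function of $g_1,\dots,g_i$, and it also equals $\zeta(g_{i+1})$. Let
$$\mathcal Z=\{z:\ |\zeta^{-1}(z)|\ge\ell^{-b}e^{\alpha\ell}\},\qquad\text{so that}\quad|\mathcal Z|\ll\ell^{b+r}.$$
Let us count the $g$ such that $z_i\notin\mathcal Z$ for at least $\eta N$ indices $i$. We choose the set of these indices, and then the blocks from left to right. At each of these indices there are at most $\ell^{-b}e^{\alpha\ell}$ choices for the next block. The total is at most
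$$2^N\ell^{-b\eta N}(C\ell^r)^{N+1}e^{\alpha n}\le2^{-N}e^{\alpha n},$$
and we discard these $g$ as well.

\medskip\noindent\emph{Step 4: many subwords are rigid.}
Let $J=\lfloor N/(2k)\rfloor$ and $R=C_1\ell$, with $C_1$ a large constant. We claim that there is a fixed finite set $F'\subset\Gamma$ such that the following holds, after one more set of $g$ has been discarded.
\begin{itemize}
\item[$(*)$] For each $j$ with $J\le j<N$, there are $\tau\in F'$ and at least $\theta J$ indices $i\in(j-J,j]$ such that $y_i\tau$ is $(z_i,R)$-rigid, where $y_i=g_{i+1}\cdots g_j$.
\end{itemize}
If the $z_i$ are reductive, this holds with $\tau=1$ for all $i$, by Lemma \ref{reductive}.

Suppose that they are parabolic, so that $r\le2$. They all lie in the same representation $W=E_{z(\mf h)}$. By \eqref{lowheight} we may discard the $g$ for which some product $y$ of $J$ consecutive blocks has $h_W(y)\le c_0J\ell$. Let $f_v$ be a unit vector on the $U_v^+$-fixed line of $W\otimes\Q_v$. Since $W$ is irreducible, Lemma \ref{generic} gives $\tau$ in a fixed finite set such that $\|y_{j-J}\tau f_v\|_v\gg\|y_{j-J}\|_v$ for all $v\in S$. Let $w$ be a rational vector spanning $z_j$, so that $y_iw$ spans $z_i$, and set
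$$\Phi(i)=\sum_{v\in S}\log\|y_i\tau f_v\|_v-\sum_{v\in S}\log\|y_iw\|_v .$$
As $\Gamma$ is bounded outside $S$, the second sum is $h(z_i)+O(1)$ plus a term independent of $i$. By \eqref{zi} it varies by $O(\ell)$. Therefore
$$\Phi(j-J)-\Phi(j)\ge c_0J\ell-O(\ell).$$
Each increment $\Phi(i-1)-\Phi(i)$ is at most $C_2\ell$, where $C_2\ge c_0$ depends only on $\Gamma$ and $\Sigma$.

If $y_i\tau$ is not $(z_i,R)$-rigid, then it pins no root. The spaces fixed by the $U_\beta$, for $\beta\in\Delta_v$, intersect in the space fixed by $U_v^+$. Hence the lines spanned by $y_iw$ and $y_i\tau f_v$ are at distance $O(e^{-R})$ from each other, for every $v\in S$. The norms of $g_i^{\pm1}$ are $e^{O(\ell)}$. So for $C_1$ large, $g_i$ stretches the two lines by the same amount up to a factor $2$, and the increment is $O(1)$. This proves $(*)$ with $\theta=c_0/(2C_2)$.

\medskip\noindent\emph{Step 5: counting chains.}
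A \emph{chain} for $g$ is a sequence $0\le i_0<\dots<i_k<N$ with two properties. All the points $z_{i_0},\dots,z_{i_k}$ belong to $\mathcal Z$. For any two consecutive terms $i<j$, the element $g_{i+1}\cdots g_j\tau$ is $(z_i,R)$-rigid for some $\tau\in F'$.

Pick $i_k\ge N/2$ with $z_{i_k}\in\mathcal Z$, and choose the other terms in decreasing order by means of $(*)$. Since $\eta N\le\theta J/2$, there are at least $\theta J/3$ choices each time. So every remaining $g$ has $\gg N^k$ chains.

For $z,z'\in\mathcal Z$, let $Y(z,z')$ be the set of $y\in\Gamma$ with $yz'=z$ such that $y\tau$ is $(z,R)$-rigid for some $\tau\in F'$. Proposition \ref{series}, applied to the pairs $(z,\tau^{-1}z')$, gives
$$\sum_{q\ge1}e^{-\alpha q\ell}\,|B(q\ell)\cap Y(z,z')|\ll\sum_{y\in Y(z,z')}e^{-\alpha|y|}\ll\ell^r .$$
An element $g$ together with a chain is determined by the following data:
\begin{itemize}
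\item the index $i_0$ and the prefix $x_{i_0}\in B(i_0\ell)$;
\item $k+1$ points of $\mathcal Z$;
\item for each of the $k$ gaps, its length $q$ and an element of the appropriate set $B(q\ell)\cap Y(z,z')$;
\item a suffix in $B(n-i_k\ell)$.
\end{itemize}
The radii of these balls add up to $n$. Comparing with \eqref{big}, we obtain
$$n^{-A}e^{\alpha n}N^k\ll n^{2r+1}\,\ell^{(k+1)(b+r)}\,\ell^{kr}\,e^{\alpha n}.$$
Hence $n^{k-A-2r-1}\ll\ell^{k+(k+1)(b+2r)}$. The exponent on the left exceeds $1$, so this contradicts \eqref{epsilon} for large $n$.
\end{proof}

\section{Proof of exponential escape}\label{expo}

We keep the hypotheses of Theorem \ref{main}. Rapid decay beats the polynomial factor in Proposition \ref{poly}, and this suffices to obtain a drift inequality at one fixed scale.

\begin{proposition}\label{cosets}
There is $c_1>0$ such that $|B(n)\cap x\Gamma'|\ll e^{(\alpha-c_1)n}$, uniformly over all $x\in\Gamma$ and all subgroups $\Gamma'\le\Gamma$ which are not Zariski dense.
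\end{proposition}

\begin{proof}
We may assume that $\Gamma'$ is infinite. The Lie algebra of its Zariski closure is then rational, non-zero and proper. Its Pl\"ucker line is fixed by $\Gamma'$ but not by $\G$. Decompose $E$, once and for all, into absolutely irreducible summands over a number field $K$. Projecting the line, we find that $\Gamma'$ fixes a $K$-point of $\PP(W)$ for some non-trivial summand $W$. It is thus enough to bound
$$|\{g\in B(n):gz=z'\}|$$
uniformly over $z,z'\in\PP(W)(K)$. Replacing $g$ by $g^{-1}$ if necessary, we may assume that $h(z')\le h(z)$.

Let $v$ be a place of $K$, and let $x\in\Gamma$ and $w\in W\setminus\{0\}$. Suppose that certain elements $y_1,y_2,\dots$ of $B(m)$ form a basis of $\End W$. By Cramer's rule, the elementary matrices are linear combinations of the $y_i$ with coefficients of height $O(m)$. Hence
$$\|x\|_v\|w\|_v\le e^{C_vm}\max_i\|xy_iw\|_v.$$
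So the elements $y\in B(m)$ with $\|xyw\|_v<e^{-C_vm}\|x\|_v\|w\|_v$ lie in a hyperplane of $\End W$. By Burnside's theorem this hyperplane cuts out a proper subvariety of $\G$, whose degree is bounded by some $D_0$. At all but finitely many places $\Gamma$ acts by isometries. Summing over the places, we conclude that for given $x\in\Gamma$ and $\xi\in\PP(W)(K)$,
$$h(xy\xi)\ge h_W(x)+h(\xi)-Cm$$
for all but $O(\delta_{\dim\G-1,D_0}(m)\,e^{\alpha m})$ elements $y\in B(m)$.

Fix $J$ with $c_0J-C\ge c_0(J+1)/2$, and put $M=(J+1)m$. Write each $g\in B(M)$ as $xy$, with $x\in B(Jm)$ and $y\in B(m)$. By \eqref{lowheight} and Proposition \ref{rapidprop},
\begin{equation}\label{drift}
|\{g\in B(M):\ h(g\xi)<h(\xi)+c_0M/2\}|\le\psi(M)\,e^{\alpha M},
\end{equation}
where $\psi$ decays rapidly and does not depend on $\xi$. We also have $h(g\xi)\ge h(\xi)-C_3M$ for all $g\in B(M)$.

Let $g=g_N\cdots g_1$, with $g_i\in B(M)$, and suppose that $gz=z'$. Follow the heights of the points $g_i\cdots g_1z$. Their total change is not positive. So at least $\vartheta N$ of the steps are of the exceptional kind counted in \eqref{drift}, where $\vartheta=c_0/(c_0+2C_3)$. Choosing first the set of these steps and then $g_1,g_2,\dots$ in turn, we find that the number of such $g$ is at most
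$$\big(2\,\psi(M)^{\vartheta}\,CM^r\big)^Ne^{\alpha MN}.$$
Fix $M$ so large that the expression in parentheses is less than $1/2$, and take $N=\lceil n/M\rceil$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We show by induction on $t<\dim\G$ that $\delta_{t,D}(n)\ll_De^{-\gamma_tn}$, with $\gamma_t>0$ independent of $D$. For $t=0$ take $\gamma_0=\alpha$. For the inductive step it suffices to consider an irreducible $V$ of dimension $t$. Its stabilizer $H$ is a proper subgroup. Lemma \ref{cs} and Proposition \ref{cosets} then allow us to take $\gamma_t=\min(\gamma_{t-1},c_1)/5$. Since $|B(n)|\ge e^{\alpha n}$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lattices}]
By Margulis' arithmeticity theorem \cite[Chapter IX]{Ma}, there is an adjoint $\Q$-simple group $\G$ such that $\G(\R)^\circ$ is the product of $G$ and a compact group, and $\Lambda$ is the isomorphic projection of a subgroup of $\G(\Q)$ commensurable with $\G(\Z)$. Here $S=\{\infty\}$ and $r$ is the real rank of $G$. If $\Lambda$ is cocompact, then $\G$ is anisotropic by Godement's criterion.

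The Lie algebra of the Zariski closure of $\Gamma$ in $\G$ surjects onto $\operatorname{Lie}G$. It therefore contains $\operatorname{Lie}G$, which has no non-zero homomorphism to a compact Lie algebra. The largest ideal contained in it is thus non-zero, and it is rational. So $\Gamma$ is Zariski dense in $\G$, and Theorem \ref{main} applies.
\end{proof}

\section{Sieving in word balls}\label{sievesec}

In this section $\G$ is simply connected. Let $\mu$ be the uniform probability measure on $B(m)$.

\begin{lemma}\label{equi}
There are constants $C_0,N\ge1$ such that the following holds for large $m$. Let $p\ne q$ be primes in $[e^{C_0m},e^{2C_0m}]$ at which $\G$ splits. Then the image of $\mu^{*N}$ in $Q=\G(\F_p)\times\G(\F_q)$ is within $e^{-m}$ of the uniform measure in total variation.
\end{lemma}

\begin{proof}
We check the hypotheses of the Bourgain--Gamburd argument.

\emph{Non-concentration.} A proper subgroup of $Q$ has a proper image in one of the two factors, say $\G(\F_p)$, since these have no common simple quotient. For large $p$, a proper subgroup of $\G(\F_p)$ lies in the zero set of a non-zero regular function of bounded degree $D$. This follows from \cite[Theorem 0.5]{LP} and Goursat's lemma, as $\F_p$ has no proper subfield and no non-trivial automorphism. The same then holds for its cosets.

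Let $(f_i)$ be a basis of the regular functions of degree at most $D$ on $\G$ over $\Q$. If $y_1,y_2,\ldots\in B(m)$ all reduce into one such coset, then $\det(f_i(y_j))$ is a rational number of height $O(m)$ which is divisible by $p$. For $C_0$ large it must vanish. So the elements of $B(m)$ reducing into the coset lie in a proper subvariety of bounded degree. By Theorem \ref{main}, every coset of a proper subgroup of $Q$ has $\mu$-measure at most $|Q|^{-\eps}$, for a fixed $\eps>0$. This bound passes to the convolution powers of $\mu$.

\emph{Approximate subgroups.} Write $Q=\prod Q_i$ with $Q_i$ quasisimple. The product theorem \cite{BGT,PS} states that a symmetric generating set $X$ of $Q_i$ satisfies $X^3=Q_i$ or $|X^3|\ge|X|^{1+\eps_0}$, with $\eps_0>0$ depending only on the rank. We deduce that a $K$-approximate subgroup $X$ of $Q$, with $K\ge2$, either has size at least $K^{-C}|Q|$ or is covered by $K^C$ cosets of a proper subgroup.

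Indeed, we may assume that $X$ generates $Q$ and that $X^3$ surjects onto each $Q_i$. Suppose that $X^j$, with $j\ge3$, surjects onto $Q'=Q_1\times\dots\times Q_{i-1}$, and work in $Q'\times Q_i$. If $X^{3j}\cap Q_i$ were central, then $X^j$ would be, modulo the centre of $Q_i$, the graph of a homomorphism, and $X$ would not generate. So $X^{5j}$ contains a non-central conjugacy class of $Q_i$. By the product theorem, $X^{O(j)}$ contains $Q_i$. By induction $X^{O(1)}=Q$, as required.

\emph{Flattening.} The weighted Balog--Szemer\'edi--Gowers lemma (\cite{BG}, \cite[Chapter 4]{Ta}) says the following. If $\nu$ is a symmetric probability measure with $\|\nu*\nu\|_2\ge\|\nu\|_2/K$, where $K\ge2$, then $\nu$ gives mass at least $K^{-C}$ to a translate of a $K^C$-approximate subgroup of size at most $K^C\|\nu\|_2^{-2}$. Take for $K$ a small power of $|Q|$. By the two preceding steps, for every $\eps'>0$ some bounded convolution power $\nu$ of the image of $\mu$ satisfies $\|\nu\|_2^2\le|Q|^{\eps'-1}$.

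Non-trivial representations of $Q$ have dimension at least $(\min(p,q)-1)/2$, which exceeds $|Q|^{2\eps'}$ for small $\eps'$. So convolution by $\nu$ has norm at most $|Q|^{-\eps'/2}$ on functions of mean zero. A further bounded power proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sieve}]
Choose $T=\lceil e^m\rceil$ primes of $\mathcal P$ in the interval $[e^{C_0m},e^{2C_0m}]$. For $g$ with law $\mu^{*N}$, count those among them for which $\pi_p(g)\notin\pi_p(Z)$. By Lemma \ref{equi}, this count has mean at least $\kappa T/2$ and variance $O(T)$. It vanishes on $Z$, so Chebyshev's inequality gives $\mu^{*N}(Z)\ll e^{-m}$. Hence
$$|B(Nm)\cap Z|\le|B(m)|^N\mu^{*N}(Z)\ll m^{rN}e^{-m}e^{\alpha Nm}.$$
Since $N$ is fixed, we conclude by taking $m=\lceil n/N\rceil$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{hilbert}]
A thin set is contained in a finite union of proper subvarieties and of sets $\varphi(X(\Q))$, where $X$ is absolutely irreducible and $\varphi:X\to\G$ is dominant and generically finite of degree at least $2$. Subvarieties are handled by Theorem \ref{main}. For a set of the second kind, \cite[Theorem 3.6.2]{Se} shows that its reduction misses a fixed positive proportion of $\G(\F_p)$, for all large $p$ which split completely in a suitable number field. We may assume that this field splits $\G$. Then (1) follows from Theorem \ref{sieve} and Chebotarev's theorem. The set in (2) is thin by \cite[\S3.3]{Se}.

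For each fixed $k\ge2$, the $k$-th powers form a thin set, since the power map has degree $k^{\operatorname{rank}\G}$. It remains to treat all $k>k_0$ at once, for some $k_0$. Let $x^k\in B(n)$. The eigenvalues of $x$ have degree at most $d$ and height $O(n/k)$. If $k>Cn$, they are roots of unity of bounded order, by the theorems of Northcott and Kronecker. For each $k$ with $k_0<k\le Cn$, they have $O(e^{C'n/k_0})$ possible values. So the elements $x^k$ in question have $O(ne^{C'n/k_0})$ characteristic polynomials altogether. Each characteristic polynomial defines a proper subvariety of bounded degree. We conclude by Theorem \ref{main}, taking $k_0>2C'/c$.
\end{proof}

\section{Concluding remarks and further questions}\label{concluding}

\subsection*{On the hypotheses}
Simplicity over $\Q$ cannot be omitted. Embed the product $F_2\times F_3$ of free groups Zariski densely in $\SL_2\times\SL_2$. For the standard generators, the subgroup $1\times F_3$ occupies a positive proportion of every ball.

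Nor can algebraic subgroups be replaced by arbitrary subgroups of infinite index. Mozes' irreducible quaternionic lattices \cite{Mo} act simply transitively on the vertices of a product of two regular trees of valencies $p+1<q+1$. For the natural generators, $|B(n)|\asymp q^n$. The stabilizer of the base vertex of the first tree has infinite index, and it contains at least $q^n$ elements of $B(n)$.

\subsection*{On the rate}
In contrast with the bounds in \cite{BCLM}, the constant $c$ of Theorem \ref{main} cannot be uniform in $\Sigma$. Suppose that a proper algebraic subgroup meets $\Gamma$ in a group containing a non-abelian free group. Add to $\Sigma$ a free basis of a subgroup of rank $k$ in that group, together with the inverses. The growth rate of $\Gamma$ is then at most $\log(2k+|\Sigma|)$, and that of the subgroup is at least $\log(2k-1)$.

\subsection*{Parabolic subgroups}
Sections \ref{products} and \ref{poincare} apply to every $\Gamma$, in particular to $\SL_d(\Z)$ for all $d$. They give the growth up to a polynomial factor, and they show that the stabilizer of a reductive point has density zero in the balls.

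For a parabolic point, some roots may fail to be pinned. The product formula compensates for one of them, and Step 4 in the proof of Proposition \ref{rapidprop} pins another. This explains the restriction $r\le2$. Does condition (c) of Theorem \ref{main} always hold? A positive answer would extend all the results of this paper to every finitely generated Zariski-dense subgroup of $\G(\Q)$. The first cases to decide are $\SL_4(\Z)$ and $\SL_2(\Z[1/6])$.

\end{document}
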